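\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Oscillatory Singularities inside Einstein--Yang--Mills Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interior of the static, spherically symmetric black holes of the $SU(2)$ Einstein--Yang--Mills equations. We prove that every coloured black hole of sufficiently large radius has no Cauchy horizon and ends in a spacelike singularity at which the metric oscillates infinitely many times, as predicted numerically in 1997. The same holds for every radius larger than one when the hair is small. By a shooting method, we also construct interiors which stop at a regular Cauchy horizon after any prescribed number of cycles.
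\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the singularity inside the coloured black holes of the $SU(2)$ Einstein--Yang--Mills equations. The existence of these black holes was proved by Smoller, Wasserman and Yau \cite{SWY} and by Breitenlohner, Forg\'acs and Maison \cite{BFM} (see \cite{VG} for their history).

We write the metric as $-\mu\sigma^2dt^2+\mu^{-1}dr^2+r^2d\Omega^2$, denote by $w(r)$ the magnetic potential, and set
\[
V=(1-w^2)^2,\qquad f=w(1-w^2),\qquad m=\tfrac r2(1-\mu).
\]
The function $m$ is the Hawking mass. In the usual units, the field equations are
\begin{equation}\label{eym}
r\mu'=1-\mu-2\mu w'^2-\frac V{r^2},\qquad (\mu\sigma w')'=-\frac{\sigma f}{r^2},\qquad r\sigma'=2w'^2\sigma .
\end{equation}
A regular event horizon of radius $r_h$ corresponds to the data
\begin{equation}\label{data}
\mu(r_h)=0,\qquad w(r_h)=a,\qquad \sigma(r_h)=1,\qquad\text{with } r_h>|1-a^2| .
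\end{equation}
They determine a unique local analytic solution, which depends analytically on $(r_h,a)$ \cite[Proposition 1]{BFM}. By symmetry we may take $a\ge0$. The values $a=0$ and $a=1$ give the Reissner--Nordstr\"om and Schwarzschild solutions.

A \emph{coloured black hole} is a solution with $w$ nonconstant which is defined for all $r>r_h$ and satisfies there $\mu>0$, $|w|<1$ and $\sup m<\infty$. The bound on $w$ is automatic \cite[Theorem 2.1]{SW}. These solutions are asymptotically flat. For every $r_h>0$ and $n\ge1$ there is one for which $w$ has $n$ zeros in $(r_h,\infty)$ \cite{SWY,BFM}.

Smoller and Wasserman \cite{SW} proved that coloured black holes extend to all $r>0$. The problem is to describe them as $r\to0$. On the basis of numerical computations and of an approximate planar system, Donets, Gal'tsov and Zotov \cite{DGZ} and Breitenlohner, Lavrelashvili and Maison \cite{BLM} predicted that, apart from exceptional cases, no Cauchy horizon forms and the metric goes through infinitely many cycles of mass inflation. This question is on the list of open problems of Van de Moortel \cite[Section 1.7.5]{VdM}. The following definition makes the predicted behavior precise.

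\begin{defn}\label{def}
A solution of \eqref{eym}--\eqref{data} has an \emph{oscillatory interior} if it is defined, with $\mu<0$, on $(0,r_h)$ and if, as $r\to0$,
\begin{enumerate}[(a)]
\item $\mu\to-\infty$, while $w$ is eventually monotone and has a finite limit different from $\pm1$;
\item each of $m$, $|w'|$ and $r^2|\mu|$ has lower limit $0$ and upper limit $+\infty$;
\item there are $r_j\downarrow0$ and $X_j\to\infty$ such that $\max_{[r_j,r_{j-1}]}w'^2\sim X_j$ and $X_{j+1}\ge e^{X_j}$ for large $j$;
\item the Kretschmann scalar tends to $+\infty$, and $\{r=0\}$ is spacelike, that is, $1/(\mu\sigma)$ is integrable near $0$.
\end{enumerate}
\end{defn}

We prove two theorems.

\begin{thm}\label{main}
There is an open set $\mathcal O$ of data $(r_h,a)$, all giving oscillatory interiors, with the following properties.
\begin{enumerate}
\item There is $\mathcal R>0$ such that $\mathcal O$ contains the data of every coloured black hole with $r_h\ge\mathcal R$, whatever its number of nodes.
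\item For every $\bar r>1$ there is $a^*>0$ such that $\mathcal O$ contains all the data with $r_h\ge\bar r$ and $0<|a|\le a^*$.
\end{enumerate}
\end{thm}

For fixed $r_h>1$, the horizon value $a$ of a coloured black hole tends to $0$ as the number of nodes increases \cite{BFM}. Hence point (2) covers all but finitely many node numbers at each such radius. It also shows that an arbitrarily small hair destroys the Cauchy horizon of the subextremal Reissner--Nordstr\"om solution.

\begin{thm}\label{shoot}
For every sufficiently large $r_h$ there are $a_1,a_2,\dots$ and $a_\infty$ in $[\frac2{15},\frac9{50}]$ with the following properties.
\begin{enumerate}
\item For $a=a_k$, the solution has a regular nondegenerate Cauchy horizon at some $r_c\in(0,r_h)$, and $w-1$ has exactly $k$ zeros in $(r_c,r_h)$.
\item For $a=a_\infty$, we have $\mu<0$ on $(0,r_h)$ and $w\to1$ as $r\to0$, while $w-1$ has infinitely many zeros and $w'$ is unbounded.
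\end{enumerate}
\end{thm}

Each zero of $w-1$ is created by one cycle of mass inflation. Point (1) confirms the hierarchy of Cauchy horizons conjectured in \cite[Section 5]{BLM}. These solutions are not coloured black holes, so that the exterior has to play a role in the proof of Theorem \ref{main}.

To our knowledge, Theorem \ref{main} gives the first asymptotically flat black holes for which an infinitely oscillating singularity is proved. We do not treat all radii, and $\mathcal R$ is not explicit. Some restriction is needed, since exceptional coloured black holes are found numerically at isolated radii \cite{DGZ,BLM}. We also make no claim about non-static perturbations.

The closest earlier work is that of Zotov \cite{Z}. He analyzes the planar system obtained by setting $r=0$, and states a local classification near the origin which includes oscillating solutions. His analysis does not decide which horizons lead to them. The passage from $r=0$ to $r>0$ along unbounded orbits is not estimated there, and it is delicate: the solution with $a=a_\infty$ contradicts \cite[Proposition 3]{Z}, according to which $w\to\pm1$ forces a singularity of Schwarzschild type. For charged scalar hair, Li and Van de Moortel \cite{LV} proved that a Kasner bounce can occur before a final Kasner regime. Infinitely many bounces are known in Bianchi IX cosmologies \cite{R}, and have been observed numerically inside anti-de Sitter black holes \cite{DHS}.

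Our induction along a cycle and our shooting argument follow the pattern of the work of Le Treust and Rota Nodari \cite{LR} on a mean-field model for a nucleon. They deal with a system having a monotone energy, whose solutions linger near saddle points for uncontrolled times. They replace it near the saddles by a conservative system, read the exit point on the first integral, and iterate along a heteroclinic cycle. A shooting argument then yields any prescribed number of nodes. Here the saddle is the Schwarzschild singularity, and the cycle passes through infinity.

There are two main difficulties. First, we need infinitely many turns, so a modification of the system could not be removed by a bound on the number of nodes as in \cite{LR}. We estimate instead the distance to two conservative systems, uniformly with respect to the state. The resulting return map was derived formally in \cite[(32)--(35)]{BLM}. Second, $w$ is not almost constant during the first turn. It makes a jump of size at least of order one, and the oscillations may stop if it lands near $1$. We show that asymptotic flatness rules this out.

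Section \ref{s2} introduces the conservative systems, states the key lemma, and derives from it an oscillation criterion and the shooting method. The key lemma is proved in Section \ref{s3}, and the theorems in Section \ref{s4}. The appendix contains the properties of the Yang--Mills field on the Schwarzschild metric that we use.

\section{The conservative problems and the shooting method}\label{s2}

\subsection{Construction of the conservative problems}
In the region $\mu<0$ we use the time $\tau=-\log r$. A dot denotes $d/d\tau$, and monotonicity refers to $\tau$. We set
\begin{gather*}
\Delta=-r\mu\sigma,\qquad \Pi=\mu\sigma w',\qquad U=V-r^2,\qquad q=\frac\Pi\Delta=-\frac{w'}r,\\
x=w'^2=r^2q^2,\qquad y=\frac{\sigma U}{r\Delta}=\frac{U}{r^2|\mu|}.
\end{gather*}
Then \eqref{eym} becomes
\begin{equation}\label{sys}
\dot\Delta=-\frac{\sigma U}r=-y\Delta,\qquad \dot\Pi=\frac{\sigma f}r,\qquad \dot w=r^2q,\qquad \dot\sigma=-2x\sigma .
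\end{equation}
A \emph{state} is a value of $(r,w,\Pi,\Delta,\sigma)$ with $r,\Delta,\sigma>0$. A subscript $0,*,1,j$ on a function indicates its value at $r_0,r_*,r_1,r_j$.

If the variations of $\Pi$ and $U$ are neglected, one finds the planar system of \cite{DGZ,BLM},
\[
\dot x=2x(y-1),\qquad \dot y=y(1+y-2x),
\]
whose origin is a saddle. The role of the energy is played by
\[
K=\Delta(1+2x+y)=\Delta+\frac{2r^2\Pi^2}\Delta+\frac{\sigma U}r,
\]
which is $r\sigma$ times the expression in the constraint \cite[(10)]{BLM}.

\begin{lem}\label{energy}
We have $\dot K=-4x\Delta+2\sigma r=-4\Pi\dot w+2\sigma r$. In particular, $K+2\sigma r$ is non-increasing.
\end{lem}
\begin{proof}
Since $dV/dw=-4f$, the system \eqref{sys} gives
\[
\frac d{d\tau}(2x\Delta)=2x\Delta(y-2)+\frac{4\sigma f\dot w}r,\qquad
\frac d{d\tau}(y\Delta)=y\Delta(1-2x)-\frac{4\sigma f\dot w}r+2\sigma r .
\]
We add these identities to $\dot\Delta=-y\Delta$. Finally, $\frac d{d\tau}(\sigma r)=-(1+2x)\sigma r$.
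\end{proof}

We compare \eqref{sys} with two conservative systems. Near the saddle, we freeze $w$ and $\sigma$ and neglect $x$ and $r^2$. The first integrals are then $K$ and
\[
\Pi^\sharp=\Pi+\frac{w}{1-w^2}\,\Delta .
\]
Away from the saddle, we freeze $\Pi$ and $U$, and $K+4\Pi w$ is a first integral. This suggests that one turn replaces $(\Pi,w)$ by $\big(\Pi^\sharp,\,w+\Delta/(4\Pi^\sharp)\big)$.

\subsection{Properties of the return map}
We measure the distance to $w=\pm1$ and to the saddle by
\[
\ell=\big||w|-1\big|,\qquad \lambda=\Big(|q|+\frac1\ell\Big)^{-1},\qquad \delta=x+|y|+\frac{r^2}{\ell^2}.
\]
Since $|1-w^2|=\ell(1+|w|)$, we have $\ell^2\le V$ and $|f|\le V/\ell$. For the same reason, if $\ell_0>0$ and $|w-w_0|\le t\ell_0$, then
\begin{equation}\label{elem}
|V-V_0|\le\big((1+t)^4-1\big)V_0,\qquad |f-f_0|\le\big((1+t)^3-1\big)\frac{V_0}{\ell_0}.
\end{equation}
The following lemma is the main tool of the paper. In its statement, $o(\cdot)$ refers to $\delta_0\to0$ and is uniform with respect to the initial state.

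\begin{lem}\label{key}
Consider the solution of \eqref{sys} issued from a state at $r_0$ with $\delta_0$ small enough. There is $r_*\in(0,r_0)$ such that $\Delta>0$ on $(r_*,r_0]$,
\begin{equation}\label{exit}
w=w_0+o(\lambda_0)\ \text{ on }[r_*,r_0],\qquad \Pi_*=\Pi_0^\sharp+o(\Delta_0/\ell_0),
\end{equation}
and one of the following alternatives holds.
\begin{enumerate}
\item[(C)] $r_*$ is a regular nondegenerate Cauchy horizon, and $\Pi_*=0$.
\item[(T)] $\Pi_*\neq0$, and there is $X>2$ such that the solution continues, with $\Delta>0$, down to $r_1=r_*/X$. Moreover,
\begin{enumerate}[(i)]
\item $\Pi=(1+o(1))\Pi_*$ on $[r_1,r_*]$, so that $w$ is strictly monotone there, and $w_1=w_*+(1+o(1))\Delta_0/(4\Pi_*)$;
\item $r_*=(1+o(1))r_0y_0$ and $1/X=(4+o(1))r_*^2\Pi_*^2/\Delta_0^2$;
\item $x_1=(1+o(1))/X\le\delta_0^2$, $|y_1|\le e^{-X/2}\le x_1$, $\Delta_1=o(\Delta_0)$ and $1/q_1=o(\lambda_0)$;
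\item $\max_{[r_1,r_0]}x=(1+o(1))X$, and $y\ge X/10$ at some $r=(1+o(1))r_*$.
\end{enumerate}
\end{enumerate}
On the set of initial states for which {\rm(T)} holds, the states at $r_*$ and $r_1$ depend continuously on the initial state.
\end{lem}

We postpone the proof to Section \ref{s3}. Iterating the lemma gives the following criterion.

\begin{prop}\label{osc}
There is $\eps>0$ with the following property. If a solution of \eqref{eym}--\eqref{data} reaches, while $\mu<0$, a state such that
\begin{equation}\label{crit}
x+|y|<\eps,\qquad |q|\ell>1/\eps,
\end{equation}
then it has an oscillatory interior.
\end{prop}
\begin{proof}
\textbf{Step 1. Induction.} Assume \eqref{crit} at $r_0$. In this step, $o(1)$ refers to $\eps\to0$. Since $r^2/\ell^2=x/(q\ell)^2$, we have $\delta_0\le2\eps$. Also $|\Pi_0^\sharp-\Pi_0|\le\Delta_0/\ell_0\le\eps|\Pi_0|$. Hence $\Pi_*=(1+o(1))\Pi_0$ and (T) holds. By \eqref{exit} and (i),
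\[
|w-w_0|\le1/|q_0|\le\eps\ell_0\quad\text{on }[r_1,r_0].
\]
By (iii), $|q_1|\ge4|q_0|$ and $x_1+|y_1|\le2\delta_0^2$. Thus \eqref{crit} holds at $r_1$, and $\delta_1\le3\delta_0^2$. By induction we obtain radii $r_j\downarrow0$ with $|q_j|\ge4^j|q_0|$, $\delta_j\to0$ and $\Delta_j\to0$.

On $(0,r_j]$ we have $|w-w_j|\le2/|q_j|$. Hence $w$ converges and stays within $2\eps\ell_0$ of $w_0$. By \eqref{elem}, $U=(1+o(1))V_0$ and $|f/U|\le2/\ell_0$ on $(0,r_0]$. So $\Delta$ decreases to $0$ and $|d\Pi/d\Delta|\le2/\ell_0$. It follows that $\Pi$ converges and stays within $2\eps|\Pi_0|$ of $\Pi_0$. In particular, $w$ is monotone.

\textbf{Step 2. Points (a) and (d).} We now fix $\eps$. The non-increasing function $K+2\sigma r$ tends to $0$ along $r_j$, so $K\to0$. Multiplying the inequalities $K\ge2r^2\Pi^2/\Delta$ and $K\ge\sigma U/r$, we get $|\mu|\ge2U\Pi^2/K^2\to\infty$. For our metric the Kretschmann scalar is a sum of squares, one of which is $4(1-\mu)^2/r^4$. Finally,
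\[
\int_0^{r_0}\frac{dr}{|\mu|\sigma}=\int_0^{r_0}\frac{|w'|}{|\Pi|}\,dr<\infty .
\]

\textbf{Step 3. Points (b) and (c).} Here $o(1)$ refers to $j\to\infty$. Let $X_{j+1}$ be the number $X$ of the turn from $r_j$ to $r_{j+1}$. By (ii) and (iii),
\[
X_{j+1}=\frac{1+o(1)}{4x_jy_j^2}=(1+o(1))\frac{X_j}{4y_j^2}\ge e^{X_j}.
\]
Together with (iii) and (iv), this proves (c) and the claim on $|w'|$.

Next, $r^2|\mu|=U/y$ and $2m=r+U/(ry)$. Both tend to $+\infty$ along $r_j$. At the point given by (iv) we have $y\to\infty$ and $ry\ge(1+o(1))Z_{j+1}/10$, where $Z_j=r_jX_j^2$. Since
\[
Z_{j+1}=(1+o(1))\,r_jy_jX_{j+1}=(1+o(1))\frac{Z_j}{4X_jy_j}
\]
and $X_jy_j\to0$, we have $Z_j\to\infty$. Hence $r^2|\mu|$ and $m$ tend to $0$ along these points.
\end{proof}

\begin{rem}
The Kasner exponents of the interior are $(h,1,1)/(h+2)$ with $h=(2x+y-1)/2$. The proof shows that they oscillate infinitely often between $(-\frac13,\frac23,\frac23)$ and $(1,0,0)$.
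\end{rem}

\subsection{The shooting method}
The criterion \eqref{crit} fails when $w$ lands at a distance of order $1/|q|$ from $1$. The relevant parameter is then
\[
\theta=(w-1)q .
\]
We call \emph{$\eps'$-admissible} a continuous family of states, indexed by a compact interval $J$, such that
\[
x+|y|+1/|q|\le\eps'\ \text{ on } J,\qquad \theta(J)=[\tfrac18,1].
\]

\begin{prop}\label{shooting}
There is $\eps'>0$ such that every $\eps'$-admissible family, with initial radii $r_0$, has the following properties.
\begin{enumerate}
\item For some parameter in $J$, alternative {\rm(C)} holds and $w-1$ has no zero in $[r_*,r_0]$.
\item There is a compact interval $J'\subset J$ on which {\rm(T)} holds and the states at $r_1$ form an $\eps'$-admissible family. On $J'$, we have $|q_1|\ge2|q_0|$, $\delta_1\le\delta_0/2$, and $w-1$ has exactly one zero in $[r_1,r_0]$.
\end{enumerate}
\end{prop}
\begin{proof}
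Here $o(1)$ refers to $\eps'\to0$. We have $\ell_0=\theta_0/|q_0|\le\eps'$, hence $\delta_0\le65\eps'$ and $\Delta_0/\ell_0\le8|\Pi_0|$. Since $w_0/(1-w_0^2)=-(1+o(1))q_0/(2\theta_0)$, formula \eqref{exit} gives
\begin{equation}\label{ratio}
\frac{\Pi_*}{\Pi_0}=1-\frac1{2\theta_0}+o(1).
\end{equation}
It also shows that $w-1$ has no zero in $[r_*,r_0]$. The ratio \eqref{ratio} is negative for $\theta_0=\frac18$ and positive for $\theta_0=1$. If (T) held on the whole of $J$, the ratio would be continuous and nonzero. This proves (1).

Next, choose a subinterval which $\theta_0$ maps onto $[\frac18,\frac38]$. By \eqref{ratio}, (T) holds on it and $\Pi_*/\Pi_0<0$. By (iii), $q_1/q_0\to-\infty$ uniformly. By (i),
\[
w_1-1=(w_0-1)\Big(\frac{4\theta_0-1}{4\theta_0-2}+o(1)\Big).
\]
The fraction equals $\frac13$ for $\theta_0=\frac18$ and $-1$ for $\theta_0=\frac38$. Thus the continuous function $\theta_1$ is negative at the first point and larger than $1$ at the second. We take for $J'$ a subinterval with $\theta_1(J')=[\frac18,1]$.

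By (iii), the new family is $\eps'$-admissible and $\delta_1\le66x_1\le\delta_0/2$. As $\theta_0$ and $\theta_1$ are positive and $q_0q_1<0$, the numbers $w_0-1$ and $w_1-1$ have opposite signs. Since $w$ is strictly monotone on $[r_1,r_*]$, there is exactly one zero.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{s3}

\begin{rem}
The solution may stay near the saddle for an arbitrarily long time $\tau$. We therefore use $\Delta$ as the variable near the saddle, and $\log\sigma$ during the rest of the turn. In each part, the exit point is given by the first integrals of the corresponding conservative system.
\end{rem}

\subsection{The passage near the saddle}\label{near}
Let $\eta=\delta_0^{1/4}$ and $Q=1/(\eta\lambda_0)$. Since $r_0^2/\lambda_0^2\le2\delta_0$, we have
\[
|q_0|\le\eta Q,\qquad Q\ell_0\ge1/\eta,\qquad r_0^2Q^2\le2\eta^2 .
\]
Let $(r_*,r_0]$ be the maximal interval on which the solution exists with $\Delta>0$ and $|q|<Q$. On this interval, \eqref{sys} gives
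\[
x\le2\eta^2\frac{r^2}{r_0^2},\qquad |w-w_0|\le\frac{r_0^2Q}2\le\eta^3\lambda_0,\qquad 0\le\log\frac{\sigma_0}\sigma\le2\eta^2 .
\]
By \eqref{elem} and $r_0^2\le\delta_0V_0$, we have $U=(1+o(1))V_0$ and $f=f_0+o(V_0/\ell_0)$. Since $\Delta'=\sigma U/r^2$ and $r^{-2}$ is not integrable at $0$, we must have $r_*>0$. All the unknowns have limits at $r_*$. Integrating $d\Pi/d\Delta=-f/U$, we find
\begin{equation}\label{Pistar}
\Pi_*=\Pi_0+\Big(\frac{w_0}{1-w_0^2}+o\Big(\frac1{\ell_0}\Big)\Big)(\Delta_0-\Delta_*),\qquad |\Pi_*|\le\frac{2\Delta_0}{\lambda_0}.
\end{equation}

Suppose first that $\Delta_*=0$. Then $\Pi_*=0$, and \eqref{exit} follows from \eqref{Pistar}. By l'H\^opital's rule, $w'=-r\Pi/\Delta$ tends to $r_*f_*/U_*$, which is the regularity condition at a horizon. Moreover $\mu'(r_*)=-U_*/r_*^3<0$. A solution with these limits coincides with the local analytic solution at $r_*$ and continues past it \cite[Section 5]{SW}. This is alternative (C).

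Suppose now that $\Delta_*>0$. Then $|q_*|=Q$, so $\Pi_*\neq0$ and $\Delta_*\le2\eta\Delta_0$ by \eqref{Pistar}. Again \eqref{exit} follows. We have
\[
\dot q=\frac{\sigma}{r\Delta}(f+qU),\qquad |f_*|\le\frac{2V_0}{\ell_0}\le2\eta QV_0<QU_* .
\]
Hence $|q|$ crosses the value $Q$ transversally, and the state at $r_*$ depends continuously on the initial state.

We locate this state with the energy. On $[r_*,r_0]$,
\[
\int x\Delta\,d\tau\le\eta^2\Delta_0,\qquad \int\sigma r\,d\tau=\int\frac{r^2}U\,|d\Delta|=o(\Delta_0).
\]
By Lemma \ref{energy}, $K_*=K_0+o(\Delta_0)=(1+o(1))\Delta_0$. Since $\Delta_*(1+2x_*)=o(\Delta_0)$, we get
\begin{equation}\label{ystar}
y_*\Delta_*=\frac{\sigma_*U_*}{r_*}=(1+o(1))\Delta_0 .
\end{equation}
Thus $y_*\to\infty$. Comparing \eqref{ystar} with $\sigma_0U_0/r_0=y_0\Delta_0$, we obtain $r_*=(1+o(1))r_0y_0$.

\subsection{The passage away from the saddle}
The next lemma is also used directly in Section \ref{s4}. In it, $o(1)$ refers to $\min(y_*,|q_*|\ell_*)\to\infty$, and constants may depend on $\Lambda$.

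\begin{lem}\label{bounce}
Let $\Lambda>0$. Consider a state at $r_*$ with $x_*\le y_*$ and $r_*^2\le\Lambda U_*$, for which $y_*$ and $|q_*|\ell_*$ are large enough. Put
\[
X=\frac{(2x_*+y_*)^2}{4x_*}\ge2y_*,\qquad r_1=\frac{r_*}X .
\]
Then the solution exists on $[r_1,r_*]$ and satisfies there $\Delta>0$, $\Pi=(1+o(1))\Pi_*$ and $\max x=(1+o(1))X$. We have $y\ge X/10$ at some $r=(1+o(1))r_*$. Finally,
\[
\Delta_1\le\Delta_*,\qquad x_1=\frac{1+o(1)}X,\qquad |y_1|\le e^{-X/2},\qquad w_1=w_*+(1+o(1))\frac{K_*}{4\Pi_*}.
\]
\end{lem}
\begin{proof}
\textbf{Step 1. Change of variables.} We set
\[
z=\log\frac{\sigma_*}\sigma,\quad \rho=\frac r{r_*},\quad P=\frac\Pi{\Pi_*},\quad G=\frac{\Delta_*}\Delta,\quad \omega=\frac{y_*}{2x_*}\ge\frac12 .
\]
Then $X=x_*(1+\omega)^2$, so that $\frac12y_*(1+\omega)\le X\le\frac32y_*(1+\omega)$. Moreover,
\begin{equation}\label{xy}
x=x_*\rho^2P^2G^2,\qquad y=y_*e^{-z}\frac{GU}{\rho\,U_*}.
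\end{equation}
Since $\dot z=2x$, we can use $z$ as the variable while $P\neq0$, and \eqref{sys} becomes
\begin{equation}\label{zsys}
\begin{aligned}
\frac{d\rho^2}{dz}&=-\frac1{x_*P^2G^2},&\qquad \frac{dw}{dz}&=\frac1{2q_*PG},\\
\frac{dG}{dz}&=\frac U{U_*}\,\frac{\omega e^{-z}}{\rho^3P^2},&\qquad \frac{dP}{dz}&=\frac f{q_*U_*}\,\frac{\omega e^{-z}}{\rho^3P^2G^2}.
\end{aligned}
\end{equation}
Freezing $U$, $P$ and $\rho$ in the equation for $G$ gives $\bar G=1+\omega(1-e^{-z})$. This function satisfies $\bar G\ge1+\frac\omega2\min(z,1)$. For $z\ge1$, we have $0\le\bar G^{-2}-(1+\omega)^{-2}\le8e^{-z}(1+\omega)^{-2}$. Splitting the integrals at $z=1$, we deduce
\begin{equation}\label{int}
\int_0^z\frac{dz'}{x_*\bar G^2}=\frac zX+O\Big(\frac1{y_*}\Big),\qquad
\int_0^\infty\frac{\omega(1+z)^3e^{-z/2}}{\bar G^2}\,dz\le C .
\end{equation}

\textbf{Step 2. Comparison with the frozen solution.} Let $[0,\bar z)$ be the maximal interval on which the solution exists with
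\[
\rho>1/X,\qquad \tfrac12<P<2,\qquad \tfrac12<G/\bar G<2 .
\]
On this interval, \eqref{zsys} and \eqref{int} give $1-\rho^2\le16z/X+O(1/y_*)\le o(1)(1+z)$. In particular, $\rho\ge\frac12$ for $z\le X/32$. For $z\ge X/32$, we have $\rho^{-3}\le X^3\le e^{z/2}$. In both cases,
\[
\rho^{-3}\le8e^{z/2},\qquad \rho^{-3}-1\le o(1)(1+z)e^{z/2}.
\]
Next, $|w-w_*|\le2z/|q_*|=o(1)z\ell_*$. Since $V_*\le(1+\Lambda)U_*$, the inequalities \eqref{elem} yield
\[
\Big|\frac U{U_*}-1\Big|\le o(1)(1+z)^4,\qquad \frac{|f|}{U_*}\le\frac{C(1+z)^3}{\ell_*}.
\]
The equation for $P$ and \eqref{int} now give $|P-1|\le C/(|q_*|\ell_*)=o(1)$. The equation for $G$ then gives
\[
|G-\bar G|\le o(1)\,\omega\int_0^z(1+z')^4e^{-z'/2}dz'\le o(1)\,\omega\min(z,1)=o(\bar G).
\]
Consequently, $1-\rho^2=(1+o(1))z/X+o(1)$. So $\bar z$ is finite, and the interval ends because $\rho$ reaches $1/X$. This occurs at $\bar z=(1+o(1))X$.

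\textbf{Step 3. The exit point.} At $\bar z$ we have $G=(1+o(1))(1+\omega)>1$, so $\Delta_1\le\Delta_*$. By \eqref{xy}, $x=(1+o(1))x_*\rho^2\bar G^2$. This gives $x_1=(1+o(1))/X$ and $x\le(1+o(1))X$, with equality at $z=\sqrt X$. At $z=1$, we have $\rho=1+o(1)$ and $y\ge(1+o(1))X/(3e)$. At $z=\bar z$, we have $|y_1|\le CX^2(1+\bar z)^4e^{-\bar z}\le e^{-X/2}$.

It remains to compute $w_1$. By Lemma \ref{energy},
\[
4\int\Pi\dot w\,d\tau=K_*-K_1+2\sigma_*r_*\int e^{-z}\,|d\rho| .
\]
Here $K_1\le2\Delta_*=o(K_*)$ and $\sigma_*r_*=y_*\Delta_*r_*^2/U_*\le\Lambda K_*$. The last integral is $o(1)$, by an integration by parts and $1-\rho\le o(1)(1+z)$. As $\Pi\dot w\ge0$, the left-hand side equals $(4+o(1))\Pi_*(w_1-w_*)$.
\end{proof}

\subsection{End of the proof of Lemma \ref{key}}
In the case $\Delta_*>0$ of Subsection \ref{near}, we have $x_*\to0$, $y_*\to\infty$, $|q_*|\ell_*\to\infty$ and $r_*^2=o(U_*)$. So Lemma \ref{bounce} applies. It gives (i), because $K_*=(1+o(1))\Delta_0$, and it gives (iv). By \eqref{ystar},
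\[
\frac1X=(4+o(1))\frac{x_*}{y_*^2}=(4+o(1))\frac{r_*^2\Pi_*^2}{\Delta_0^2},
\]
which completes (ii). With \eqref{Pistar}, we get $1/X\le Cr_0^2y_0^2/\lambda_0^2\le C\delta_0^3$. Also $\Delta_1\le2\eta\Delta_0$ and $|q_1|\ge Q/2$. This proves (iii). Finally, $r_1$ is a continuous function of the state at $r_*$, and hence so is the state at $r_1$. \qed

\section{Proof of Theorems \ref{main} and \ref{shoot}}\label{s4}

We define $\mathcal O$ as the set of data whose solution reaches, while $\mu<0$, a state satisfying \eqref{crit}. It is open by continuous dependence, and its elements give oscillatory interiors by Proposition \ref{osc}.

In the variable $s=r/r_h$, with $\kappa=r_h^{-2}$, the system \eqref{eym} reads
\[
s\mu_s=1-\mu-\kappa\Big(2\mu w_s^2+\frac V{s^2}\Big),\qquad (\mu\sigma w_s)_s=-\frac{\sigma f}{s^2},\qquad s\sigma_s=2\kappa w_s^2\sigma .
\]
We may treat $\kappa$ as a constant unknown in \cite[Proposition 1]{BFM}. Hence, if $r_h\to\infty$ and $a\to\bar a$, then $(\mu,\sigma,w)$ tends to $(1-1/s,1,W_{\bar a})$ in $C^1$ on compact intervals where the limit exists. Here $W_a$ is the solution, regular at $s=1$, of
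\begin{equation}\label{test}
s(s-1)W''+W'+W(1-W^2)=0,\qquad W(1)=a .
\end{equation}
By Lemma \ref{inside}, the limit $\alpha(a)=W_a(0^+)$ exists and lies in $(a,1)$ for $0<a<1$. We put $\alpha(0)=0$. The next three lemmas concern sequences of data, and their conclusions hold for large index.

\begin{lem}\label{large}
Let $r_h\to\infty$ and $0<a\to\bar a\in[0,1)$, and put $\alpha=\alpha(\bar a)$. Then alternative {\rm(T)} holds for the state at $r_0=r_h^{-1/2}$. We have $\Delta>0$ and $\Pi>0$ on $[r_1,r_h)$, and
\[
x_1+|y_1|\to0,\qquad q_1\to+\infty,\qquad w_1\to1+\frac{(1-\alpha)(1-3\alpha)}{4\alpha}\in(0,+\infty].
\]
\end{lem}
\begin{proof}
As long as $\Delta>0$ and $w<1$, both $\Pi$ and $w$ are positive and increasing by \eqref{sys}. We also have $\sigma\le1$ and $\Pi\le1/r$.

Fix $\gamma>0$ small. Down to $r=\gamma r_h$ we use the convergence above, which gives $\Delta=(1-\gamma+o(1))r_h$ and $w=W_{\bar a}(\gamma)+o(1)$ at this point. For $r_0\le r\le\gamma r_h$, as long as $\Delta\ge r_h/2$ and $w<1$, we have $|w'|=r\Pi/\Delta\le2/r_h$ and $|\Delta'|\le1+r^{-2}$. So $w$ changes by at most $2\gamma$, and $\Delta$ by at most $\gamma r_h+r_h^{1/2}$. Since $\alpha<1$, both conditions persist down to $r_0$. As $\gamma$ is arbitrary, $w_0\to\alpha$ and $\Delta_0/r_h\to1$. Moreover,
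\[
\Pi_0\le r_h^{1/2},\qquad x_0\le4r_h^{-2},\qquad |y_0|\le2r_h^{-1/2},
\]
so that $\delta_0\to0$.

We apply Lemma \ref{key}. On $[r_*,r_0]$ we still have $w<1$, hence $\Pi_*>0$ and (T) holds. By \eqref{exit}, $\Pi_*/\Delta_0\to\alpha/(1-\alpha^2)$. By (i), $w_1$ tends to $\alpha+(1-\alpha^2)/(4\alpha)$, which is the stated limit. The other limits follow from (iii).
\end{proof}

\begin{lem}\label{small}
Let $r_h\to r_+\in(1,\infty)$ and $0<a\to0$. Then $(r_h,a)\in\mathcal O$.
\end{lem}
\begin{proof}
Let $r_-=1/r_+$. For every $\gamma>0$, the solution converges in $C^1$, down to $r_-+\gamma$, to the Reissner--Nordstr\"om solution
\[
w=0,\qquad \sigma=1,\qquad \Delta=(r_+-r)(r-r_-)/r .
\]
In particular, $q\to0$ there. As in the previous proof, $\Pi$ and $w$ are positive and increasing.

Fix $M>0$ and take $\gamma$ small depending on $M$. We continue the solution from $r_-+\gamma$ as long as $\Delta>0$, $q<M$ and $r>r_--\gamma$. There $|w'|\le M$, so $w$ and $\log\sigma$ are $O(\gamma)+o(1)$. Hence $\Delta'$ is close to $r_-^{-2}-1>0$, and $\Delta$ would vanish before $r_--\gamma$. Since $\Pi$ is positive and increasing, $q$ reaches $M$ first, at some radius $r_*$. As $\gamma$ is arbitrary,
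\[
r_*\to r_-,\quad w_*\to0,\quad \sigma_*\to1,\quad \Pi_*=M\Delta_*\to0,\quad x_*/y_*\to0,\quad y_*\to\infty .
\]
By a diagonal argument, these limits remain true if $M$ tends to $+\infty$ slowly enough along the sequence.

Then $q_*\ell_*\to\infty$ and $r_*^2/U_*$ is bounded, so Lemma \ref{bounce} applies. Since $K_*\ge\sigma_*U_*/r_*$ is bounded away from $0$ and $0<\Pi_*\to0$, we get $w_1\to+\infty$. Also $q_1\ge M/2$ and $x_1+|y_1|\to0$. Thus \eqref{crit} holds at $r_1$.
\end{proof}

\begin{lem}\label{flat}
Consider coloured black holes with $r_h\to\infty$ and $0<a\to\bar a$. Then $\bar a<1$ and $\alpha(\bar a)\neq\frac13$.
\end{lem}
\begin{proof}
Passing to the limit, we get $|W_{\bar a}|\le1$ on $[1,\infty)$. By Lemma \ref{outside}, $\bar a\notin[\frac2{15},\frac9{50}]$. If $\bar a<1$, Lemma \ref{inside} then gives $\alpha(\bar a)\ne\frac13$.

Suppose that $\bar a=1$. In the exterior, $p=-r\mu w'$ satisfies
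\[
rw'=-p/\mu,\qquad rp'=(1-2w'^2)p+f .
\]
At $r=10r_h$ we have $w\to1$, $0<p\to0$ and $\mu\to\frac9{10}$. For larger $r$, as long as $0<p<4$ and $\mu>\frac45$, we have $|w'|\le5/r$ and $0\le m'=\mu w'^2+V/(2r^2)\le C/r^2$. Hence $\frac9{10}-o(1)\le\mu\le1$ and
\[
-\frac{dp}{dw}=\mu\Big(1-o(1)+\frac fp\Big).
\]
Recall that $|f|<\frac25$ for $|w|\le1$. While $w\ge0$, the right-hand side is at least $\frac34$. So $p$ increases with $r$, and it exceeds $\frac12$ if $w$ reaches $0$. From then on it keeps increasing. Where $p\ge1$ the right-hand side is less than $\frac32$, so $p$ stays below $4$. Therefore $rw'\le-p(10r_h)<0$ for all $r\ge10r_h$, which contradicts $|w|<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (1) fails, there is a sequence of coloured black holes with data outside $\mathcal O$, $r_h\to\infty$ and $0<a\to\bar a$. By Lemma \ref{flat}, $\bar a<1$ and $\alpha(\bar a)\neq\frac13$. In Lemma \ref{large}, the limit of $w_1$ is then different from $\pm1$. So $|q_1|\ell_1\to\infty$ and \eqref{crit} holds at $r_1$, a contradiction.

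If (2) fails, there is a sequence of data outside $\mathcal O$ with $0<a\to0$ and $r_h\to r_+\in[\bar r,\infty]$. This contradicts Lemma \ref{small} if $r_+<\infty$, and Lemma \ref{large} with $\alpha=0$ if $r_+=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shoot}]
Let $I=[\frac2{15},\frac9{50}]$. By Lemma \ref{large} and the compactness of $I$, for $r_h$ large the state at $r_1$ is defined for all $a\in I$ and satisfies $x_1+|y_1|+1/q_1\le\eps'$. It is continuous in $a$ by Lemma \ref{key}. Since $\alpha(\frac2{15})<\frac13<\alpha(\frac9{50})<1$, we have, for $r_h$ large, $\theta_1>1$ at $a=\frac2{15}$ and $\theta_1<0$ at $a=\frac9{50}$. Hence these states form an $\eps'$-admissible family on some interval $J_1\subset I$. For $a\in J_1$, the function $w$ is strictly monotone on $[r_1,r_h]$ and $w_1>1$. So $w-1$ has exactly one zero there.

Point (2) of Proposition \ref{shooting} gives, by induction, compact intervals $J_1\supset J_2\supset\cdots$ with the following property. On $J_k$, the states at $r_k$ form an $\eps'$-admissible family and $w-1$ has exactly $k$ zeros in $[r_k,r_h]$. Point (1) of the same proposition provides $a_k\in J_k$.

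Finally, take $a_\infty\in\bigcap_kJ_k$. Then $r_k\to0$, $\delta_k\to0$ and $|w_k-1|\le1/|q_k|\to0$. By \eqref{exit} and (i), $w\to1$. By (iii) and (iv), $w'$ is unbounded.
\end{proof}

\appendix
\section{The Yang--Mills field on the Schwarzschild metric}

In this appendix $W=W_a$ is the solution of \eqref{test}, $f=f(W)$, and a prime denotes $d/ds$.

\begin{lem}\label{inside}
For $0<a<1$, the function $W$ is defined on $(0,1]$, is decreasing in $s$, and $\alpha(a)=W(0^+)$ belongs to $(a,1)$. Moreover, $\alpha(a)<\frac13$ for $a\le\frac2{15}$ and $\alpha(a)>\frac13$ for $a\ge\frac9{50}$.
\end{lem}
\begin{proof}
The equation can be written as $((1/s-1)W')'=f/s^2$, so that
\begin{equation}\label{mean}
-W'(s)=\frac s{1-s}\int_s^1\frac{f(W(u))}{u^2}\,du .
\end{equation}
The right-hand side is an average of $f(W)$ over $[s,1]$. Hence $-1<W'<0$ as long as $W<1$. Let $v=1-W$. Since $f=2v-v^2(3-v)$, we find
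\[
(1-s)(2v-sv')=\int_s^1v^2(3-v)\,du>0 .
\]
Thus $v/s^2$ is decreasing in $s$, and $v\ge(1-a)s^2>0$ on $(0,1]$. Letting $s\to0$ in the same identity, we get $v(0^+)>0$.

The solution of $s(s-1)L''+L'+L=0$ which is regular at $s=1$, with $L(1)=1$, is $L={}_2F_1(A,\bar A;1;1-s)$, where $A=(-1+i\sqrt3)/2$. Its coefficients are positive, and Gauss's formula gives
\[
L(0)=|\Gamma(1-A)|^{-2}=\frac1\pi\cosh\frac{\pi\sqrt3}2<\frac52 .
\]
Since $(1/s-1)(W'L-WL')=\int_s^1W^3L\,u^{-2}du>0$, we have $W\le aL$ on $(0,1]$. Hence $\alpha(a)<\frac52a$, which proves the first bound.

If $\alpha(a)\le\frac13$, then $f\ge\frac89a$ on $(0,1]$, and \eqref{mean} gives $\alpha(a)\ge\frac{17}9a$. This forces $a\le\frac3{17}<\frac9{50}$.
\end{proof}

\begin{lem}\label{outside}
For $\frac2{15}\le a\le\frac9{50}$, the function $W$ does not stay in $[-1,1]$ on $[1,\infty)$.
\end{lem}
\begin{proof}
Suppose that it does. Then $|W|<1$, by uniqueness. We use the function $\phi=1/(1+W)$, which is affine for the explicit solution with $a=2-\sqrt3$ found in \cite{BCC}. It satisfies
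\begin{equation}\label{phi}
s(s-1)\phi\phi''=2s(s-1)\phi'^2-\phi\phi'+(1-\phi)(2\phi-1).
\end{equation}
Put $N=(s-1)^2\phi^{-3}\phi''$ and $\Psi=(4s-3)\phi'-4\phi+3$. Differentiating \eqref{phi}, we obtain
\begin{equation}\label{coop}
N'=\frac{(s-1)\phi'}{s\phi^4}\,\Psi,\qquad \Psi'=\frac{(4s-3)\phi^3}{(s-1)^2}\,N .
\end{equation}
We also use $t=\log s$, $\beta=1-e^{-t}$ and $p=-(s-1)W'$, for which
\begin{equation}\label{Wp}
W_t=-p/\beta,\qquad p_t=p+cW,\qquad c=1-W^2\in(0,1].
\end{equation}

\textbf{Step 1. $W$ has a critical point.} Otherwise $\phi'>0$ on $[1,\infty)$. We have $N(1)=0$ and $\Psi(1)=(4a-1-a^2)/(1+a)<0$. By \eqref{coop}, $N$ and $\Psi$ are negative and decreasing for $s>1$. Hence $\phi''\le-k\phi^3/s^2$ for $s\ge2$, with some $k>0$. Integrating from $s$ to $\infty$, we get $\phi'\ge k\phi^3/s$. So $\phi$ blows up at a finite point, a contradiction.

\textbf{Step 2. At the first critical point, $t>\frac52$ and $W<-\frac15$.} On $[0,\frac52]$ we use the comparison functions
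\[
g=t\Big(1-\frac t2+\frac{t^2}{24}\Big),\qquad \tilde p=e^{t/2}g,\qquad \tilde W=\tilde p_t-\tilde p .
\]
We have $g>0$ on $(0,\frac52]$, $\tilde W(0)=1$ and $\tilde W(\frac52)<0$. From $1+\frac t2\le\frac t\beta\le1+\frac t2+\frac{t^2}{12}$ we get
\[
e^{-t/2}\Big(\tilde W_t+\frac{\tilde p}\beta\Big)=g_{tt}+\Big(\frac1\beta-\frac14\Big)g\le-\frac{t^3}{32}+\frac{t^4}{288}\le0 .
\]
While $p>0$, the quotients $R=W/p$ and $\tilde R=\tilde W/\tilde p$ satisfy
\[
R_t\ge-\frac1\beta-R-R^2,\qquad \tilde R_t\le-\frac1\beta-\tilde R-\tilde R^2 .
\]
As $t\to0$, we have $tR\to1/(1-a^2)>1$ and $t\tilde R\to1$. Hence $R\ge\tilde R$. At a first zero of $p$, the quotient $R$ would tend to $-\infty$. So $p>0$ on $(0,\frac52]$.

As long as $\tilde W>0$, we have $(\log W)_t=-1/(\beta R)\ge(\log\tilde W)_t$, hence $a\tilde W\le W\le a$. By \eqref{Wp}, this gives $p\ge a(1-a^2)\tilde p$. Afterwards $\tilde R\le0$, so $(\log p)_t=1+cR\ge1+\tilde R=(\log\tilde p)_t$, and the same bound persists. Therefore
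\[
\frac{a-W|_{t=5/2}}{a(1-a^2)}\ge\int_0^{5/2}e^{t/2}\Big(1+\frac t2\Big)\Big(1-\frac t2+\frac{t^2}{24}\Big)dt=\frac{10}3-\frac{35}{192}e^{5/4}>2.69 .
\]
Since $1-a^2\ge0.9676$, we obtain $W|_{t=5/2}<-1.6\,a<-\frac15$.

\textbf{Step 3. Conclusion.} We replace $W$ by $-W$ and start from the first critical point. There $p=0$ and $W=b\in(\frac15,1)$, and from there on $\beta\ge0.9$. By \eqref{Wp}, $p$ is positive and increasing until $W$ vanishes, at some point $s_2$. Before $s_2$, we have $-dp/dW=\beta(1+f/p)$. This gives first $p\ge0.9(b-W)$, and then
\[
p(s_2)^2\ge1.8\int_0^b\big(0.9(b-W)+f\big)dW=0.9\Big(1.9\,b^2-\frac{b^4}2\Big)>\frac1{16}.
\]
At $s_2$ we have $\phi=1$, $\phi'=p/(s-1)>0$ and $\Psi>4p-1>0$. By \eqref{phi}, $s(s-1)\phi''=\phi'(2sp-1)>0$ there. By \eqref{coop}, the functions $\phi'$, $N$ and $\Psi$ remain positive and increasing for $s\ge s_2$. Hence $\phi_t>0$ and $\phi_{tt}\ge s^2\phi''\ge N(s_2)\phi^3$. So $\phi$ blows up at a finite point, which contradicts $|W|<1$.
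\end{proof}

\end{document}
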